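\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\x}{\mathbf x}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\mathbf e}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\chiind}{\chi^{\mathrm{ind}}}

\title{Sharp exponential bounds in Euclidean Ramsey theory for graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a graph $H$, let $\chi_H(\R^n)$ be the least number of colors in a coloring of $\R^n$ in which no color class contains a copy of $H$ with all edges of length one. This function is known to grow exponentially with $n$, but the bases of the known general lower bounds tend to $1$ as $H$ grows.

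We prove that $\chi_H(\R^n)\ge 2^n$ for every graph $H$ and all large $n$, and that $2$ is the largest constant with this property. More precisely, if $\rho(H)$ is the infimum of the radii of the balls containing such a copy of $H$, then $\chi_H(\R^n)\ge(1+1/(\sqrt2\rho(H))+o(1))^n$, and this function of $\rho(H)$ is best possible throughout the range $1/2<\rho(H)<1/\sqrt2$. For the equilateral triangle, the base improves from $1.074\dots$ to $2.224\dots$.

We also find the exact growth rate for every graph $H$ in balls of moderate radius $R$: it equals $R/\rho(H)$. All results hold for induced copies as well, and no measurability is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The chromatic number $\chi_H(\R^n)$ in growing dimensions, its optimal lower bound}

A central problem of Euclidean Ramsey theory~\cite{EG} asks how many colors are needed to color a space of high dimension without a monochromatic copy of a given configuration. We consider its version for graphs, introduced by Axenovich, Liu, and Sagdeev~\cite{ALS}.

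All our graphs are finite and have at least one edge. A \emph{unit-copy} of $H$ is the image of an injective map $V(H)\to\R^n$ that sends adjacent vertices to points at distance $1$. It is \emph{induced} if no other pair of its points is at distance $1$. For $X\subseteq\R^n$, let $\chi_H(X)$ (resp., $\chiind_H(X)$) be the least number of colors in a coloring of $X$ without a monochromatic unit-copy (resp., induced unit-copy) of $H$. Clearly, $\chiind_H(X)\le\chi_H(X)$. The value $\chi_{K_2}(\R^n)$ is the chromatic number $\chi(\R^n)$ of the space, and $\chi_{K_k}(\R^n)$ is the classical Ramsey function $\chi(\R^n,\triangle_k)$ of the regular simplex with $k$ vertices.

Let $\rho(H)$ be the infimum of the radii of the balls, of any dimension, that contain a unit-copy of $H$. We always have $1/2\le\rho(H)<1/\sqrt2$. It was observed in~\cite{ALS} that a theorem of Prosanov~\cite{Pr} gives $\chi_H(\R^n)\le(1+1/\rho(H)+o(1))^n$. In contrast, the general lower bounds in~\cite{ALS} have bases that approach $1$ as $H$ grows. Our main result gives the best possible lower bound in terms of $\rho(H)$.

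\begin{theorem}\label{thm:main}
The following holds as $n\to\infty$:
\begin{enumerate}
\item For every graph $H$,
\[
\chi_H(\R^n)\ge\chiind_H(\R^n)\ge\Big(1+\frac1{\sqrt2\,\rho(H)}+o(1)\Big)^n.
\]
In particular, $\chiind_H(\R^n)\ge2^n$ for all sufficiently large $n$.
\item For every $\rho\in(1/2,1/\sqrt2)$ and $\varepsilon>0$, there is a graph $H$ with $\rho(H)\le\rho$ such that $\chi_H(\R^n)\le(1+1/(\sqrt2\rho)+\varepsilon)^n$ for all sufficiently large $n$.
\end{enumerate}
\end{theorem}

For regular simplices, the growth rate tends to exactly $2$ as the number of vertices increases.

\begin{theorem}\label{thm:simplex}
For every $k\ge2$, we have $\chi(\R^n,\triangle_k)\ge(1+\sqrt{k/(k-1)}+o(1))^n$. For every $\varepsilon>0$, we have $\chi(\R^n,\triangle_k)\le(2+\varepsilon)^n$ whenever $k$ and $n$ are sufficiently large.
\end{theorem}

In a ball that is not too large, we obtain the exact growth rate for each individual graph. Let $B(z,R)$ denote the closed ball in $\R^n$ with center $z$ and radius $R$.

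\begin{theorem}\label{thm:ball}
Let $H$ be a graph and $\rho(H)<R\le\sqrt{\rho(H)^2+1/2}$. Then both $\chi_H(B(0,R))$ and $\chiind_H(B(0,R))$ are equal to $(R/\rho(H)+o(1))^n$.
\end{theorem}

\subsection{Approximate unit-copies and regularity in Gaussian space}\label{sec:tools}

The lower bounds rest on three general results. Let $V(H)=[k]=\{1,\dots,k\}$ and $\ell=|E(H)|$. For $\x=(x_1,\dots,x_k)\in(\R^n)^k$, put
\[
Q(\x)=\big(\|x_u-x_v\|^2\big)_{uv\in E(H)}\in\R^\ell .
\]
We call $\x$ an \emph{$\eta$-copy} of $H$ if $\|Q(\x)-\one\|_\infty\le\eta$, where $\one=(1,\dots,1)$. A bounded measurable set is \emph{$H$-free} if its closure contains no $0$-copy of $H$. We write $|A|$ for the Lebesgue measure and $\vol A=|A|/|B(0,1)|$, so that a ball of radius $R$ has $\vol$ equal to $R^n$.

\begin{proposition}\label{prop:transfer}
Let $n$ be sufficiently large in terms of $H$, and let $\Omega\subseteq\R^n$ be a closed ball or cube. Then $\Omega$ contains a compact $H$-free set of measure at least $|\Omega|/(2\chiind_H(\Omega))$.
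\end{proposition}

\begin{proposition}\label{prop:exact}
For every graph $H$ and every $D>1$, there is $\eta>0$ such that the following holds for all sufficiently large $n$. If $A\subseteq B(z,10)$ is $H$-free, then the set of $\eta$-copies of $H$ in $A^k$ has $\vol^{\otimes k}$-measure at most $D^{-n}$.
\end{proposition}

So it is enough to find an exponentially small proportion of approximate copies, provided that the base does not depend on the precision. We find them as images of correlated Gaussian vectors.

Let $\gamma$ be the Gaussian measure $N(0,I/n)$ on $\R^n$. A \emph{correlation matrix} is a positive semidefinite matrix $\Gamma$ with unit diagonal. Random vectors $h_1,\dots,h_k$ are \emph{$\Gamma$-correlated} if they are centered and jointly Gaussian with $\E h_uh_v^T=\Gamma_{uv}I/n$. For $k=2$ and $\Gamma_{12}=t$, we say \emph{$t$-correlated}.

In the next theorem, $n$ runs through a sequence tending to infinity, and limits are taken along a fixed non-principal ultrafilter. Sets and maps depend on the term of the sequence, while numbers do not.

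\begin{theorem}\label{thm:reg}
Let $x:\R^n\to B(0,1)$ be measurable and $\zeta>0$. There are numbers $a,\xi_0,\dots,\xi_d\ge0$, a set $Z\subseteq\R^n$ with $\lim\gamma(Z)>0$, and maps $Y,b_0,\dots,b_d:\R^n\to\R^n$, where $b_0$ is constant, such that the following holds:
\begin{enumerate}
\item On $Z$, we have $\|x-Y-\sum_jb_j\|\le\zeta$ and $\big|\|Y\|^2-a\big|\le\zeta$.
\item Let $t\in[-1,1]$ and let $g,h$ be $t$-correlated. Then, in probability,
\[
\ip{b_i(g)}{b_j(h)}\to\delta_{ij}\,\xi_jt^j,\qquad \ip{b_i(g)}{Y(h)}\to0,
\]
and if $|t|<1$, then also $\ip{Y(g)}{Y(h)}\to0$.
\end{enumerate}
\end{theorem}

Informally, an arbitrary bounded map, restricted to a suitable set, transforms inner products by a fixed polynomial with nonnegative coefficients. This gives us intermediate value arguments inside sets that have no connectivity at all.

The constant in Theorem~\ref{thm:main} has a simple explanation. Suppose that a color class is a disjoint union of balls of radius $\rho(H)$ and is exponentially denser than the theorem allows. Then the concentric balls of radius $\rho(H)+1/\sqrt2$ cover some point $y$ exponentially many times. Points at distance $1/\sqrt2$ from $y$ in nearly orthogonal directions nearly form a unit simplex. The three results above let us turn this picture into a proof for arbitrary color classes.

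\subsection{Background on exponential bounds in Euclidean Ramsey theory}

For a long time, the best bounds on $\chi(\R^n)$ had bases $1.239\dots$ and $3$. They are due to Raigorodskii~\cite{Ra}, who refined the method of Frankl and Wilson~\cite{FW}, and to Larman and Rogers~\cite{LR}. Recently, Davies~\cite{D1} proved that the ordinary and the measurable chromatic numbers agree for $n\ge4$ and that
\[
(2+o(1))^n\le\chi(\R^n)\le(3\sqrt3/2+o(1))^n .
\]
The upper bound was also obtained by Hoffman, see~\cite{D2}. By a theorem of Alm\'asi, Axenovich, and Sagdeev~\cite{AAS}, the same bounds hold for $\chi_H(\R^n)$ when $H$ is a subgraph of an edge layer of a hypercube. The double-cap theorem of Ibiapina, Gomes, Pio, Belo, and Ferreira~\cite{IG} is an exact spherical counterpart of the case $H=K_2$, $R=1/\sqrt2$ of Theorem~\ref{thm:ball}. Theorem~\ref{thm:main} includes $K_2$, with base $1+\sqrt2$, but our concern is with the graphs that these two-point results do not reach.

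For such graphs much less was known. Frankl and R\"odl~\cite{FR} proved exponential growth for every simplex. To our knowledge, the best explicit base for $\triangle_k$ was $(1.239\dots)^{1/k}$, due to Kupavskii, Sagdeev, and Zakharov~\cite{KSZ}, while the base in Prosanov's upper bound~\cite{Pr} tends to $1+\sqrt2$ as $k\to\infty$. For $m$-partite graphs, the base in \cite[Theorem~1.10]{ALS} tends to $1$ doubly exponentially in $m$. Theorem~\ref{thm:main} replaces it by $1+\sqrt{m/(m-1)}$.

Several ingredients of our proofs have predecessors. For $H=K_2$, a transfer to measurable sets as in Proposition~\ref{prop:transfer} is due to Davies~\cite{D1}. Our proof follows the circle method approach of Magyar~\cite{Ma} and of Lyall and Magyar~\cite{LM} to simplices in $\Z^n$. Proposition~\ref{prop:exact} uses the Fourier decay that underlies the work of Bourgain~\cite{Bo} and the analytic bounds for one distance~\cite{BPT,D1}; see Castro-Silva~\cite{CS} for supersaturation in a fixed dimension. The proof of Theorem~\ref{thm:reg} adapts the decomposition of Gaussian polynomials by De and Servedio~\cite{DS}, which is related to the contraction criterion of Nualart and Peccati~\cite{NP}. The clouds of Section~\ref{sec:lower} are modeled on the pure states of spin glass theory, see Subag~\cite{Su}. Enlarging balls until they overlap goes back to Blichfeldt~\cite{Bl}, and the graphs in Theorem~\ref{thm:main}~(2) are sampled in the spirit of Feige, Langberg, and Schechtman~\cite{FLS}.

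\subsection{Basic observations on $\rho(H)$ and known results}

Let $\tau(H)$ be the least $t$ for which some correlation matrix $\Gamma$ has $\Gamma_{uv}=t$ for all $uv\in E(H)$. If $\vartheta=\vartheta(\bar H)$ is the Lov\'asz number of the complement of $H$, then $\tau(H)=-1/(\vartheta-1)$, see~\cite{KMS}, and $2\rho(H)^2=1-1/\vartheta$, see~\cite{CST} and \cite[Section~5]{ALS}. Thus
\begin{equation}\label{eq:tau}
1-\tau(H)=\frac1{2\rho(H)^2}.
\end{equation}
In particular, $\rho(K_k)^2=(k-1)/(2k)$. For the Kneser graph of $j$-subsets of $[m]$, where $m\ge2j$, we have $\vartheta=m/j$ by~\cite{Lo}. So the values of $\rho(H)$ are dense in $[1/2,1/\sqrt2]$.

We need two more known results. The first is a special case of \cite[Theorem~1]{CDP}.

\begin{lemma}[Chen--Dafnis--Paouris]\label{lem:hyper}
Let $h_1,\dots,h_k$ be $\Gamma$-correlated, where $\sigma I\preceq\Gamma\preceq\sigma'I$ and $\sigma>0$. Then for all measurable sets $Z_1,\dots,Z_k$,
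\[
\prod_v\gamma(Z_v)^{1/\sigma}\le\Pr[h_v\in Z_v\text{ for all }v]\le\prod_v\gamma(Z_v)^{1/\sigma'}.
\]
\end{lemma}

Below, $\nabla^2$ is the Hessian in the sense of Alexandrov, which exists almost everywhere for a convex function.

\begin{lemma}[Brenier~\cite{Br}, McCann~{\cite[Section~4]{Mc}}]\label{lem:brenier}
Let $K\subseteq\R^n$ be bounded and of positive measure. There is a convex $\psi:\R^n\to\R$ such that $\nabla\psi$ maps $\gamma$ to the uniform probability measure on $K$, and $\det\nabla^2\psi$ equals $|K|$ times the density of $\gamma$ almost everywhere. Moreover, $|\nabla\varphi(G)|\ge\int_G\det\nabla^2\varphi$ for every convex $\varphi:\R^n\to\R$ and every Borel set $G$.
\end{lemma}

Section~\ref{sec:approx} contains the proofs of Propositions~\ref{prop:transfer} and~\ref{prop:exact}, and Section~\ref{sec:reg} that of Theorem~\ref{thm:reg}. We derive the lower bounds of Theorems~\ref{thm:main}--\ref{thm:ball} in Section~\ref{sec:lower} and the upper bounds in Section~\ref{sec:upper}. Open problems are collected in Section~\ref{sec:open}.

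\section{Proofs of results on approximate unit-copies}\label{sec:approx}

\subsection{Preliminary lemmas}

Write $\ee(\theta)=e^{2\pi i\theta}$. For a closed ball or cube $\Omega$ and a measurable $f:\Omega\to[0,1]$, let
\[
\Psi_f(\beta)=\int_{\Omega^k}\ee\big(\ip\beta{Q(\x)}\big)\prod_vf(x_v)\,d\x,\qquad\beta\in\R^\ell .
\]

\begin{lemma}\label{lem:decay}
We have $|\Psi_f(\beta)|\le|\Omega|^k\min\{1,|\Omega|^{-1}\|\beta\|_\infty^{-n/2}\}$. Hence, for $n>2\ell$, the image of the measure $\prod_vf(x_v)\,d\x$ under $Q$ has the continuous density $\Phi_f(w)=\int\Psi_f(\beta)\ee(-\ip\beta w)\,d\beta$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:decay}]
Choose an edge $uv$ with $|\beta_{uv}|=\|\beta\|_\infty$ and fix all variables except $x_u,x_v$. What remains has the form $\iint F(x_u)G(x_v)\ee(-2\beta_{uv}\ip{x_u}{x_v})$ with $|F|,|G|\le1_\Omega$. By Plancherel's theorem, its modulus is at most $|2\beta_{uv}|^{-n/2}|\Omega|$.
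\end{proof}

The next lemma is a discrete analogue of this estimate.

\begin{lemma}\label{lem:sieve}
Let $\alpha=a/q+\theta$, where $a/q$ is reduced, $q\le2P$, and $|\theta|\le1/(2qP)$. The matrix $(\ee(\alpha xy))$, where $x$ and $y$ range over intervals of $P$ integers, has operator norm $O\big(P(q+qP^2|\theta|)^{-1/2}\big)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:sieve}]
Let $w$ be an integer with $|w|\le P$, so that $|w\theta|\le1/(2q)$. If the distance from $\alpha w$ to $\Z$ is less than $1/(4P)$, then $q$ divides $w$ and $|w\theta|<1/(4P)$. Since $q+qP^2|\theta|\le3P$, the number of such $w$ is $M=O(P/(q+qP^2|\theta|))$. Thus the points $\alpha y$ can be split into $M$ classes that are $1/(4P)$-separated modulo $1$. By the large sieve inequality~\cite{Mo}, each class gives a submatrix of squared norm at most $P+4P$. So the squared norm of the whole matrix is at most $5PM$.
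\end{proof}

\subsection{Proofs of Propositions~\ref{prop:exact} and~\ref{prop:transfer}}

\begin{proof}[Proof of Proposition~\ref{prop:exact}]
Let $\Omega=B(z,10)$, $f=1_A$, and $j=\lceil n/4\rceil$. Since $|\Omega|^{-1}\le n^{n/2}$, Lemma~\ref{lem:decay} gives
\[
\int\|\beta\|_\infty^j|\Psi_f(\beta)|\,d\beta\le C n^{j+\ell}|\Omega|^k
\]
for large $n$, where $C=C(H)$. So $\Phi_f$ is $j$ times continuously differentiable. As the closure of $A$ is compact and contains no $0$-copy, $\Phi_f$ vanishes in a neighborhood of $\one$. For $\|w-\one\|_\infty\le\eta\le1/(2\pi\ell)$, Taylor's formula at $\one$ now gives
\[
\Phi_f(w)\le\frac{(2\pi\ell\eta)^j}{j!}\,Cn^{j+\ell}|\Omega|^k\le Cn^\ell e^n(2\pi\ell\eta)^{n/4}|\Omega|^k .
\]
Integrating over these $w$, we see that the $\eta$-copies have $\vol^{\otimes k}$-measure at most $Cn^\ell(10^ke)^n(2\pi\ell\eta)^{n/4}$. For small $\eta$ and large $n$, this is at most $D^{-n}$.
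\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:transfer}]
Take a coloring of $\Omega$ in $r=\chiind_H(\Omega)$ colors with no monochromatic induced unit-copy of $H$. In this proof $n\ge3k^2$ is fixed, and implicit constants may depend on $n$, $H$, and $\Omega$.

{\bf Step 1.} We first construct a limit of a color class. For a class $A$ and a grid $\Lambda=z+N^{-1}\Z^n$, where $N$ is a positive integer, let $\nu_\Lambda=N^{-n}\sum_{x\in A\cap\Lambda}\delta_x$. Let $\mathcal F$ be the intersection, over all positive integers $q$, of the weak closures of the sets $\{\nu_\Lambda:q\mid N\}$. Then $\mathcal F$ is compact, and its members are measures with densities $f:\Omega\to[0,1]$. Along a subsequence of the grids $(j!)^{-1}\Z^n$, the measures of all $r$ classes converge, and the limits sum to $1_\Omega$. So we can choose $A$ such that some member of $\mathcal F$ has mass at least $|\Omega|/r$.

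Let $\varphi_1=1,\varphi_2,\dots$ be dense in $C(\Omega)$. By compactness, there is $f\in\mathcal F$ for which the sequence $(\int f\varphi_i)_i$ is lexicographically largest. Then $\int f\ge|\Omega|/r$, and if $f$ is an average of finitely many members of $\mathcal F$, then all of them equal $f$.

Take grids with $\nu_\Lambda\to f$ such that every $q$ eventually divides $N$. For a fixed $q$, the measure $\nu_\Lambda$ is the average of the measures of the $q^n$ subgrids $z+N^{-1}(c+q\Z^n)$, and all limit points of these lie in $\mathcal F$. Hence the measure of each subgrid converges to $f$ as well.

{\bf Step 2.} We show that $\Phi_f(\one)=0$. Let $T$ be the number of $0$-copies of $H$ in $(A\cap\Lambda)^k$. Since $N^2Q(\x)\in\Z^\ell$ for $\x\in\Lambda^k$,
\[
N^{2\ell-nk}T=N^{2\ell}\int_{(\R/\Z)^\ell}S(\alpha)\,d\alpha,\qquad
S(\alpha)=N^{-nk}\sum_{\x\in(A\cap\Lambda)^k}\ee\big(N^2\ip\alpha{Q(\x)-\one}\big).
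\]
Let $P$ be a sufficiently large constant multiple of $N$. By Dirichlet's theorem, we can write $\alpha_e=a_e/q_e+\beta_e/N^2$ for each edge $e$, subject to the conditions of Lemma~\ref{lem:sieve} and with $q_e$ as small as possible. Fix the positions of all vertices except the ends of $e$, and apply the $n$th tensor power of the matrix from that lemma. We get $S(\alpha)=O\big((q_e(1+|\beta_e|))^{-n/2}\big)$ for every $e$. As $n\ge6\ell$, this yields
\begin{equation}\label{eq:major}
S(\alpha)=O\Big(\prod_eq_e^{-3}(1+|\beta_e|)^{-3}\Big).
\end{equation}
The right-hand side gives a finite value when summed over all fractions modulo $1$ and integrated over $\beta\in\R^\ell$. Thus $T=O(N^{nk-2\ell})$.

None of the counted tuples is an induced unit-copy. So each of them satisfies an additional equation $\|x_u-x_v\|^2=0$ or $\|x_u-x_v\|^2=1$ for some non-adjacent pair $u,v$. The same estimate with $\ell+1$ equations shows that $N^{2\ell-nk}T\to0$.

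On the other hand, fix $\omega\in(\mathbb Q/\Z)^\ell$ with a common denominator $q$. Let $G(\omega)$ be the mean of $\ee(\sum_{uv}\omega_{uv}(c_u-c_v)^2)$ over $c\in(\Z/q\Z)^k$. Splitting $\Lambda$ into subgrids and using Step~1, we obtain
\[
S(\omega+\beta/N^2)\to G(\omega)^n\,\Psi_f(\beta)\,\ee(-\ip\beta\one)
\]
for every $\beta$. For large $N$, the expression $\omega+\beta/N^2$ is exactly the one chosen above. Hence~\eqref{eq:major} and dominated convergence give $\Phi_f(\one)\sum_\omega G(\omega)^n=0$.

It remains to see that the sum is nonzero. We have $G(0)=1$. If $2\omega=0$, then the phase is linear modulo $1$, so $G(\omega)\in\{0,1\}$. If the largest denominator of a coordinate of $2\omega$ is $q\ge2$, then the Cauchy--Schwarz inequality in the two corresponding variables gives $|G(\omega)|\le q^{-1/2}$. These terms contribute at most $\sum_{q\ge2}(2q^2)^\ell q^{-n/2}$ in modulus, which is less than $1$ if $n$ is large in terms of $H$.

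{\bf Step 3.} Choose $\varepsilon>0$ such that $F=\{f\ge\varepsilon\}$ has measure greater than $|\Omega|/(2r)$. By Step~2, $\Phi_{1_F}(\one)=0$. Take a compact set of density points of $F$ of measure at least $|\Omega|/(2r)$. We claim that it is $H$-free.

Suppose that it contains a $0$-copy $\x$. Choose $\delta>0$ with $|B(x_v,2\delta)\setminus F|\le|B(0,\delta)|/(2k)$ for all $v$. Let $e_1,\dots,e_k$ be orthonormal vectors orthogonal to all $x_v$. For small $\theta>0$, the points $\sqrt{1-\theta}\,x_v+\sqrt{\theta/2}\,e_v$ form a $0$-copy in the interior of $U=\prod_vB(x_v,\delta)$. They are linearly independent, so $Q$ is a submersion there. Hence the $\eta$-copies in $U$ have measure at least $c\eta^\ell$ for some $c>0$ and all small $\eta$.

Each of these copies is moved into $F^k$ by at least half of the translations by vectors of $B(0,\delta)$. So the $\eta$-copies in $F^k$ have measure at least $c\eta^\ell/2$. Letting $\eta\to0$, we get $\Phi_{1_F}(\one)>0$, a contradiction.
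\end{proof}

\section{Proof of the regularity theorem in Gaussian space}\label{sec:reg}

\subsection{Preliminary lemmas}

We keep the conventions of Theorem~\ref{thm:reg} and rescale the argument so that $\gamma$ is standard. Bounded sequences in a sequence of Hilbert spaces, taken modulo those whose norm tends to $0$, form a Hilbert space, the ultraproduct. We regard sequences of tensors and of $L^2$ functions as elements of such spaces.

We use the following standard facts on Wiener chaos, see~\cite{Ja}. Let $W$ be a Euclidean space. A tensor $f\in(\R^n)^{\otimes j}\otimes W$ defines a $W$-valued Hermite polynomial $I_j(f)$ of degree $j$. We call the first $j$ slots of $f$ \emph{Gaussian}; $I_j(f)$ depends only on the symmetrization of $f$ in these slots. For symmetric scalar tensors,
\begin{equation}\label{eq:product}
I_i(f)I_j(f')=\sum_{r=0}^{\min(i,j)}r!\binom ir\binom jrI_{i+j-2r}(f\otimes_rf'),
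\end{equation}
where $\otimes_r$ contracts $r$ pairs of slots. If $g,h$ are $t$-correlated, then $\E[I_j(f)(h)\mid g]=t^jI_j(f)(g)$. By a \emph{polynomial} we mean a sequence of polynomial maps of bounded degree and bounded $L^2$ norm. All moments of a polynomial are bounded. So for products of polynomials and bounded functions, convergence to $0$ in probability, in $L^1$, and in $L^2$ are equivalent.

Consider a partition of the slots of a tensor into two nonempty groups. We say that a bounded sequence of tensors is \emph{split} along it if it is a tensor product of two bounded sequences on these groups. We say that it is \emph{flat} along it if the corresponding matrix has operator norm tending to $0$. Being flat is the same as being orthogonal to all split sequences. Thus, for any given family of partitions,
\begin{equation}\label{eq:split}
\text{every sequence is a flat one plus a limit of finite sums of split ones.}
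\end{equation}
Here, flat refers to all partitions of the family, and split to at least one.

For $W=\R^n$, call $I_j(f)$ \emph{regular} if $f$ is flat along all partitions of its $j+1$ slots. Symmetrization preserves this property, and all constants are regular. The regular polynomials of degree $j$ form a closed subspace $\mathcal R_j$ of the ultraproduct.

\begin{lemma}\label{lem:regular}
Let $V\in\mathcal R_i$, $V'\in\mathcal R_j$, and let $g,h$ be $t$-correlated. Then $\ip{V(g)}{V'(h)}$ tends to $t^j\lim\E\ip V{V'}$ in $L^2$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:regular}]
Write $h=tg+\sqrt{1-t^2}g'$ and apply~\eqref{eq:product} in the variables $(g,g')$, contracting also the two $W$-slots. If $r<i$, then the norm of the resulting tensor is at most the operator norm of the first tensor along some partition times the norm of the second. So it tends to $0$, and the same holds if $r<j$. Only the constant term, with $r=i=j$, survives.
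\end{proof}

\begin{lemma}\label{lem:chaos}
Let $Y:\R^n\to B(0,1)$ satisfy $\E|\ip YV|\to0$ for every regular $V$. Then $\E|\ip Y{MY}|\to0$ for every matrix-valued polynomial $M$, where matrices carry the Hilbert--Schmidt norm.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:chaos}]
First, we show by induction on the degree that $\E|\ip YF|\to0$ for every vector-valued polynomial $F$. By~\eqref{eq:split}, it suffices to consider $F=I_j(f\otimes f')$, where $f$ consists of $i\ge1$ Gaussian slots. By~\eqref{eq:product}, $F$ equals $I_i(f)I_{j-i}(f')$ up to terms of lower degree. The first factor is a scalar, so the induction hypothesis applies.

For $M=I_j(f)$, we again use induction and~\eqref{eq:split}, now with all partitions of the $j+2$ slots. Let $f$ be split. If the two matrix slots are in the same group, we argue as above. Otherwise, $M=F\otimes F'$ up to terms of lower degree, and $\ip YF\ip Y{F'}\to0$ by the first part.

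Finally, let $f$ be flat and symmetric in the Gaussian slots. By~\eqref{eq:product}, $\E\operatorname{tr}(MM^TMM^T)$ is a sum of a bounded number of complete contractions of four copies of $f$. In each of them, the first two copies are contracted with each other in one matrix slot but not in the other. So their contraction has norm tending to $0$ by flatness, and the whole term tends to $0$. It remains to note that $\ip Y{MY}^4\le\operatorname{tr}(MM^TMM^T)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:reg}}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
Let $\{V_i\}$ be the union of orthonormal bases of all the spaces $\mathcal R_j$, and consider the scalar functions $\phi_i=\ip x{V_i}$. By Lemma~\ref{lem:regular} with $t=1$, we have $\ip{V_i}{V_{i'}}\to\delta_{ii'}$ in $L^2$. So for every finite set of indices, up to errors that tend to $0$ in $L^1$,
\[
\Big\|\sum\phi_iV_i\Big\|^2=\sum\phi_i^2\qquad\text{and}\qquad\Big\|x-\sum\phi_iV_i\Big\|^2=\|x\|^2-\sum\phi_i^2\le1 .
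\]
Hence $\sum_i\lim\E\phi_i^2\le1$. Only countably many terms of this sum are nonzero, say those with $i=1,2,\dots$, and $Y=x-\sum_{i\ge1}\phi_iV_i$ converges in the ultraproduct. Composition with the nearest-point projection onto $B(0,1)$ is a contraction of the ultraproduct, and it fixes all partial sums for $Y$. So we may assume that $\|Y\|\le1$. By construction, $\E|\ip Y{V}|\to0$ for every basis element $V$, and thus for every regular $V$.

Let $g,h$ be $t$-correlated and let $V$ be regular. Lemma~\ref{lem:chaos} with $M(h)=\E[V(g)\otimes V(g)\mid h]$ gives $\E\ip{V(g)}{Y(h)}^2\to0$. Next, let $M_j$ be the Hermite component of degree $j$ of $Y\otimes Y$. The same lemma gives $\E\|M_j\|^2=\E\ip Y{M_jY}\to0$. Therefore, for $|t|<1$,
\[
\E\ip{Y(g)}{Y(h)}^2=\sum_jt^j\,\E\|M_j\|^2\to0 .
\]

Choose $J\ge1$ such that $x-Y-\sum_{i\le J}\phi_iV_i$ has norm at most $\zeta/4$ in the ultraproduct. With limiting probability at least $3/4$, this vector has length at most $\zeta/2$ and $\|V_i\|\le2$ for all $i\le J$. Partition this event into finitely many sets, on each of which $\phi_1,\dots,\phi_J,\|Y\|^2$ are within $\zeta/(4J)$ of some constants $c_1,\dots,c_J$ and $a\ge0$. Let $Z$ be one of these sets with $\lim\gamma(Z)>0$. Let $b_j$ and $\xi_j$ be the sums of $c_iV_i$ and of $c_i^2$, respectively, over the indices $i\le J$ with $V_i\in\mathcal R_j$. Then (1) holds, and (2) follows from Lemma~\ref{lem:regular} and the previous paragraph.
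\end{proof}

\section{Proofs of the lower bounds}\label{sec:lower}

\subsection{Preliminary lemmas}\label{sec:prelim}

Fix a graph $H$, a number $t_0\in(\tau(H),0)$, and a number $\alpha\in(0,1)$ with $\alpha^2\ge|t_0|$. Consider a sequence of $H$-free sets $K\subseteq B(0,R)$, where $R\le1$, $\vol K\ge4^{-n}$, and $n\to\infty$. Put $s=\lim(\vol K)^{1/n}\in[1/4,1]$.

Let $x=\nabla\psi$ be the map from Lemma~\ref{lem:brenier}, modified on a null set to take values in $K$. Apply Theorem~\ref{thm:reg} to $x$ with a small $\zeta>0$, and define
\[
\Delta(t)=a+\sum_j\xi_j(1-t^j),\qquad m_u(g)=\sum_ju^jb_j(g).
\]
In this section, all constants in $O(\cdot)$ are absolute. The following three facts are obtained by substituting $Y+\sum_jb_j$ for $x$ and expanding the inner products. First,
\begin{equation}\label{eq:norm}
a+\sum_j\xi_j\le R^2+O(\zeta).
\end{equation}
Second, let $|t|<1$ and let $g,h$ be $t$-correlated. Outside an event of probability $o(1)$,
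\begin{equation}\label{eq:dist}
g,h\in Z\quad\text{implies}\quad\|x(g)-x(h)\|^2=2\Delta(t)+O(\zeta).
\end{equation}
Third, let $u\in[0,1)$ and $h_i=ug+\sqrt{1-u^2}g_i$, where $g,g_1,g_2,\dots$ are independent with law $\gamma$. Outside an event of probability $o(1)$, the condition $h_1,h_2\in Z$ implies
\begin{equation}\label{eq:pure}
\|x(h_1)-m_u(g)\|^2=\Delta(u^2)+O(\zeta),\qquad\ip{x(h_1)-m_u(g)}{x(h_2)-m_u(g)}=O(\zeta).
\end{equation}

\begin{lemma}\label{lem:gap}
There is $\eta_0=\eta_0(H,t_0,\alpha)>0$ such that $|\Delta(t)-1/2|\ge\eta_0$ for all $t\in[t_0,\alpha^2]$, provided that $\zeta$ is small in terms of $H,t_0,\alpha$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:gap}]
For each such $t$, there is a correlation matrix $\Gamma\succeq\sigma I$ with the entry $t$ on all edges of $H$, where $\sigma=\sigma(H,t_0,\alpha)>0$. Indeed, take a convex combination of $I$ with the matrix defining $\tau(H)$ or with the all-ones matrix.

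Let $h_1,\dots,h_k$ be $\Gamma$-correlated, and suppose that $|\Delta(t)-1/2|<\eta_0$. By Lemma~\ref{lem:hyper} and~\eqref{eq:dist}, with positive limiting probability all $\|h_v\|\le2$ and $(x(h_v))_v$ is a $3\eta_0$-copy of $H$. Where all $\|h_v\|\le2$, the density of $(h_v)_v$ with respect to $\gamma^{\otimes k}$ is at most $(e^2/\sqrt\sigma)^{nk}$. The image of $\gamma$ under $x$ is at most $4^n\vol$. So the $3\eta_0$-copies in $K^k$ have $\vol^{\otimes k}$-measure at least a positive constant times $(4e^2/\sqrt\sigma)^{-nk}$. For small $\eta_0$, this contradicts Proposition~\ref{prop:exact}.
\end{proof}

\begin{lemma}\label{lem:volume}
Let $u\in(0,1)$ and $\lim\gamma(G)>0$. Then the $O(\sqrt\zeta)$-neighborhood of $m_u(G)$ has $\vol$ at least $(us-o(1))^n$. Moreover, $\xi_1\ge s^2-O(\zeta^{1/4})$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:volume}]
Let $N=\lceil1/\zeta\rceil$, take $h_1,\dots,h_N$ as in~\eqref{eq:pure}, and put $F=\frac1N\sum_ix(h_i)$. By Lemma~\ref{lem:hyper}, with positive limiting probability $g\in G$ and all $h_i\in Z$. By~\eqref{eq:pure}, we may also require that $\|F-m_u(g)\|^2=O(\zeta)$. We may further require that $g$ and all $h_i$ lie in the shell $\{h:|\|h\|-1|\le n^{-1/4}\}$. Fix $g_1,\dots,g_N$ so that the set $G'$ of all $g$ satisfying these conditions has $\lim\gamma(G')>0$.

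On the shell, the density of $\gamma$ with respect to $\vol$ is $e^{o(n)}$. So $\vol G'\ge e^{-o(n)}$, and $(\det\nabla^2\psi)^{1/n}=s+o(1)$ almost everywhere on the shell. As a function of $g$, the map $F$ is the gradient of a convex function with Hessian $\frac uN\sum_i\nabla^2\psi(h_i)$. By Minkowski's determinant inequality, this Hessian has determinant at least $(us-o(1))^n$ almost everywhere on $G'$. Lemma~\ref{lem:brenier} gives $\vol F(G')\ge(us-o(1))^n$, which proves the first claim.

Now apply it to the set $G$ on which $\|m_u-b_0\|^2\le\sum_{j\ge1}\xi_ju^{2j}+\zeta$. Comparing volumes, we get $u^2s^2\le\xi_1u^2+O(u^4)+O(\sqrt\zeta)$. The second claim follows by taking $u=\zeta^{1/8}$.
\end{proof}

An \emph{$\eta$-cloud} is a triple $(\mu,m,q)$, where $\mu$ is a probability measure on $\R^n$, $m\in\R^n$, and $q\in[0,1]$, such that
\[
\int\big(\|x-m\|^2-q\big)^2d\mu(x)\le\eta^2\qquad\text{and}\qquad\int\ip{x-m}w^2d\mu(x)\le\eta^2\quad\text{for all unit }w .
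\]
The next lemma says that an $H$-free set can be steered, through a chain of clouds, toward any point of a much larger set.

\begin{lemma}\label{lem:chain}
Let $1<\lambda<1+1/(\sqrt2\rho(H))$. There is $D>1$ such that for every $\eta\in(0,1)$ there are $L$ and $p>0$ with the following property for all sufficiently large $n$. Let $K\subseteq B(c,1/\sqrt2)$ be $H$-free with $\vol K\ge4^{-n}$. Then there is an open set $U\subseteq B(c,4)$ with $\vol U\ge\lambda^n\vol K$ such that for every $y\in U$ there are $\eta$-clouds $(\mu_l,m_l,q_l)$, $0\le l\le L$, satisfying:
\begin{enumerate}
\item $\mu_l(K)=1$, $\mu_l\le D^n\vol$, and $m_l\in B(c,2)$ for all $l$;
\item $\|m_{l+1}-m_l\|\le\eta$ and $|q_{l+1}-q_l|\le\eta$ for all $l<L$;
\item $\mu_0\le(p\vol K)^{-1}\vol$ and $\|m_L-y\|^2+q_L\le1/2+\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
By~\eqref{eq:tau}, we can choose $t_0$ and $\alpha$ as above with $\alpha+\sqrt{\alpha^2-t_0}>\lambda$. Put $D=30/\sqrt{1-\alpha^2}$, $L=\lceil2/((1-\alpha)\eta)\rceil$, and $u_l=\alpha l/L$.

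If no $p$ works, then there is a sequence of sets $K$ with $c=0$ and $n\to\infty$ whose $j$th term fails for $p=1/j$. Apply the above construction to this sequence, with $R=1/\sqrt2$ and with $\zeta$ small in terms of $H,\lambda,t_0,\alpha,\eta$. We shall find a single $p>0$ that works for infinitely many terms, which is a contradiction.

By~\eqref{eq:norm}, $\Delta(0)\le1/2+O(\zeta)$. Since $\Delta$ is continuous, Lemma~\ref{lem:gap} implies that $\Delta<1/2$ on $[t_0,\alpha^2]$. Let $\kappa=\sqrt{1/2-\Delta(\alpha^2)}$. As $\alpha^2\ge|t_0|$,
\[
\kappa^2\ge\Delta(t_0)-\Delta(\alpha^2)=\sum_j\xi_j(\alpha^{2j}-t_0^j)\ge\xi_1(\alpha^2-t_0).
\]
By Lemma~\ref{lem:volume} and the choice of $\zeta$, it follows that $\alpha s+\kappa>\lambda s$.

For $g\in\R^n$, let $m_l=m_{u_l}(g)$ and $q_l=\Delta(u_l^2)$. Let $h=u_lg+\sqrt{1-u_l^2}g_1$, let $\pi_l(g)$ be the probability that $h\in Z$, and let $\mu_l$ be the law of $x(h)$ conditioned on this event. Applying Lemma~\ref{lem:hyper} to the sets $\{\pi_l<p\}$ and $Z$, we get $\gamma\{\pi_l<p\}\le p^{1-\alpha}/\gamma(Z)$. So for some $p>0$, the set $G$ on which all $\pi_l\ge p$ has $\lim\gamma(G)\ge1/2$. After removing from $G$ a set of measure $o(1)$, we may assume the following for all $g\in G$.

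First, $\|g\|\le2$ and $\|m_l\|\le2$. The density of $h$ with respect to $\gamma$ is then at most $(1-u_l^2)^{-n/2}e^{n\|g\|^2/2}$, and it equals $1$ for $l=0$. Since $4e^2<30$, this gives (1) and the first part of (3).

Second, $\|m_{l+1}-m_l\|^2\le\sum_j\xi_j(u_{l+1}^j-u_l^j)^2+\zeta$. For every $j$, we have $u_{l+1}^j-u_l^j\le(u_{l+1}-u_l)/(1-\alpha)\le\eta/2$. Since $\sum_j\xi_j\le1$, this gives (2).

Third, given $g$, the exceptional event in~\eqref{eq:pure} has probability at most $p^2\zeta^2$ for each $u=u_l$. Thus
\[
\int\big(\|x-m_l\|^2-q_l\big)^2d\mu_l=O(\zeta^2),\qquad\iint\ip{x-m_l}{x'-m_l}^2\,d\mu_l\,d\mu_l=O(\zeta^2).
\]
The last integral is the squared Hilbert--Schmidt norm of $\int(x-m_l)(x-m_l)^Td\mu_l$. So this matrix has operator norm $O(\zeta)$, and $(\mu_l,m_l,q_l)$ is an $\eta$-cloud.

Let $U$ be the open $(\kappa+O(\sqrt\zeta))$-neighborhood of $m_\alpha(G)$. By Lemma~\ref{lem:volume} and the Brunn--Minkowski inequality, $\vol U\ge(\alpha s+\kappa-o(1))^n\ge\lambda^n\vol K$. For every $y\in U$, some $g\in G$ satisfies $\|m_\alpha(g)-y\|^2+\Delta(\alpha^2)\le1/2+O(\sqrt\zeta)$. The clouds of this $g$ are as required.
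\end{proof}

\subsection{Proofs of the lower bounds in Theorems~\ref{thm:main}, \ref{thm:simplex}, and~\ref{thm:ball}}

The lower bound in Theorem~\ref{thm:simplex} is the case $H=K_k$ of Theorem~\ref{thm:main}~(1).

\begin{proof}[Proof of Theorem~\ref{thm:main}~(1)]
Let $1<\lambda_0<\lambda<1+1/(\sqrt2\rho(H))$. Take $D$ from Lemma~\ref{lem:chain}, then $\eta$ small in terms of $H$ and $D$, then $L$ and $p$ from the same lemma, and finally an integer $N>k+4/(\eta p)$. Suppose that $n$ is large and $\chiind_H(\R^n)\le\lambda_0^n$.

Let $\Omega$ be a cube so large that its $5$-neighborhood $\Omega^+$ has measure at most $2|\Omega|$. By Proposition~\ref{prop:transfer}, there is a compact $H$-free set $A\subseteq\Omega$ with $|A|\ge\lambda_0^{-n}|\Omega|/2$.

{\bf Step 1.} We cut disjoint pieces $K_1,K_2,\dots$ out of $A$ greedily. The piece $K_i$ is the intersection of the remaining part of $A$ with a ball of radius $1/\sqrt2$, chosen to maximize its measure. We stop when less than half of $A$ remains. Averaging over the centers in $\Omega^+$ gives $\vol K_i\ge(\sqrt2\lambda_0)^{-n}/8\ge4^{-n}$.

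By the pigeonhole principle, there are $v>0$ and a set $I$ of indices such that $v\le\vol K_i\le2v$ for $i\in I$ and $\sum_{i\in I}\vol K_i\ge(\vol A)/(4n)$. The greedy choice at the first index of $I$ shows that
\begin{equation}\label{eq:greedy}
\sum_{i\in I}\vol\big(K_i\cap B(z,1/\sqrt2)\big)\le2v\qquad\text{for every }z\in\R^n .
\end{equation}

{\bf Step 2.} Lemma~\ref{lem:chain} gives sets $U_i\subseteq\Omega^+$, $i\in I$, of total measure at least $(\lambda/\lambda_0)^n|\Omega^+|/(16n)$. So some point $y$ lies in exponentially many of them. For these $i$, let $(\mu_{il},m_{il},q_{il})$ be the clouds corresponding to $y$. All their supports and centers lie in $B(y,6)$. Put
\[
d_l(i,j)=\|m_{il}-m_{jl}\|^2+q_{il}+q_{jl},\qquad w_{il}(z)=\|m_{il}-z\|^2+q_{il}.
\]
Let $X_{il}$ be independent random points with laws $\mu_{il}$. Expanding the squares and using the definition of a cloud, we get for $i\ne j$ and $z\in B(y,6)$ that
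\begin{equation}\label{eq:conc}
\E\big(\|X_{il}-X_{jl}\|^2-d_l(i,j)\big)^2=O(\eta^2),\qquad\E\big(\|X_{il}-z\|^2-w_{il}(z)\big)^2=O(\eta^2).
\end{equation}

Color each pair $\{i,j\}$ by the vector $(\lfloor d_l(i,j)/\eta\rfloor)_{l=0}^L$. The number of colors does not depend on $n$. By the Ramsey theorem, there is a monochromatic set of $N$ indices, and we keep only those. Let $d_l$ be the average of $d_l(i,j)$ over their pairs. Then $|d_l(i,j)-d_l|\le\eta$ and $|d_{l+1}-d_l|=O(\eta)$. Moreover,
\begin{equation}\label{eq:var}
\frac{d_l}2=\min_z\frac1N\sum_iw_{il}(z)+O(1/N),
\end{equation}
where the minimum is attained at the centroid of the points $m_{il}$.

{\bf Step 3.} Taking $z=y$ in~\eqref{eq:var}, we get $d_L\le1+O(\eta)$. We claim that $d_0\ge1-O(\eta)$. Otherwise, for the centroid $z$ and a large absolute constant $C$, the average of $w_{i0}(z)$ is at most $1/2-2C\eta$. By Markov's inequality, at least $\eta N$ indices satisfy $w_{i0}(z)\le1/2-C\eta$. For each of them, \eqref{eq:conc} gives $\mu_{i0}(B(z,1/\sqrt2))\ge1/2$, and hence $\vol(K_i\cap B(z,1/\sqrt2))\ge pv/2$. This contradicts~\eqref{eq:greedy}, since $\eta Np>4$.

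Therefore $d_l=1+O(\eta)$ for some $l$. By~\eqref{eq:conc} and Chebyshev's inequality, any $k$ of the points $X_{il}$ form an $O(k\eta)$-copy of $K_k$, and thus of $H$, with probability at least $1/2$. Their joint law is at most $D^{kn}\vol^{\otimes k}$. So the $O(k\eta)$-copies of $H$ in $A\cap B(y,10)$ have measure at least $D^{-kn}/2$. As $D$ does not depend on $\eta$, this contradicts Proposition~\ref{prop:exact} applied with $2D^k$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:ball}]
Suppose that $\chiind_H(B(0,R))\le(R/\rho)^n$ for some $\rho>\rho(H)$ and infinitely many $n$. Proposition~\ref{prop:transfer} gives a sequence of $H$-free sets $K\subseteq B(0,R)$ as in Section~\ref{sec:prelim}, with $s\ge\rho$. By~\eqref{eq:tau} and the assumption on $R$, we can choose $t_0$ and $\alpha$ such that $R^2-\alpha^2s^2<1/2<s^2(1-t_0)$. For small $\zeta$, Lemma~\ref{lem:volume} and~\eqref{eq:norm} give
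\[
\Delta(t_0)\ge\xi_1(1-t_0)>1/2\qquad\text{and}\qquad\Delta(\alpha^2)\le R^2-\alpha^2\xi_1+O(\zeta)<1/2 .
\]
So $\Delta$ takes the value $1/2$ on $[t_0,\alpha^2]$, contrary to Lemma~\ref{lem:gap}.
\end{proof}

\section{Proofs of the upper bounds}\label{sec:upper}

\subsection{Preliminary lemmas}

\begin{lemma}\label{lem:coloring}
For all $\rho_0,\varepsilon>0$, there is $t$ such that the following holds for all sufficiently large $n$. One can partition $\R^n$ into pieces, each contained in a ball of radius $\rho_0$, and color the pieces in at most $(1+1/(\sqrt2\rho_0)+\varepsilon)^n$ colors so that no ball of radius $1/\sqrt2$ meets $t$ pieces of the same color.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:coloring}]
Let $\delta>0$ be small and $\Lambda=\delta n^{-1/2}\Z^n$, so that every point is within $\delta$ of $\Lambda$. The number $M(r)$ of points of $\Lambda$ in $B(0,r)$ lies between $|B(0,r-\delta)|/\det\Lambda$ and $|B(0,r+\delta)|/\det\Lambda$. Put $R=1/\sqrt2+\rho_0+\delta$ and $q=\lceil e^{2\delta n}M(R)/M(\rho_0-\delta)\rceil$. For small $\delta$, this is an allowed number of colors.

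Select each pair $(c,i)\in\Lambda\times[q]$ independently with probability $e^{-\delta n}/M(R)$. Call $z\in\Lambda$ \emph{bad} if no selected pair has $c\in B(z,\rho_0-\delta)$, or if some $t$ selected pairs with the same $i$ have $c\in B(z,R)$. This event has probability at most $\exp(-e^{\delta n})+qe^{-\delta tn}$. It is independent of all but $M(2R)\le C^n$ of the other such events, where $C=C(\rho_0,\delta)$. For large $t$, the Lov\'asz local lemma and compactness give a selection with no bad point.

Assign each point of $\R^n$ to a selected pair $(c,i)$ with $c$ within distance $\rho_0$. The points assigned to $(c,i)$ form a piece of color $i$. If a ball of radius $1/\sqrt2$ met $t$ pieces of the same color, then a point of $\Lambda$ nearest to its center would be bad.
\end{proof}

\begin{lemma}\label{lem:graph}
Let $F$ be a graph and $\rho(F)<\rho<1/\sqrt2$. There is a graph $H$ with $\rho(H)\le\rho$ such that for every partition of $V(H)$, some copy of $F$ in $H$ either lies in one part or has all its vertices in distinct parts.
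\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:graph}]
Let $V(F)=[k]$ and $\tau=1-1/(2\rho^2)<0$. Choose $\tau_1\in(\tau(F),\tau)$ and define $\theta\in(0,1)$ by $(1-\theta)\tau_1=\tau$. Let $\Gamma$ be a positive definite correlation matrix with the entry $\tau_1$ on all edges of $F$, and let $h_1,\dots,h_k\in\R^d$ be $\Gamma$-correlated. There are $\varepsilon,c>0$, independent of $d$, such that each of the following events has probability at least $3c$:
\begin{enumerate}
\item[(a)] all $h_v$ lie in a given set of $\gamma$-measure at least $\varepsilon$;
\item[(b)] all $h_v$ lie in distinct parts of a given partition into sets of $\gamma$-measure at most $2\varepsilon$.
\end{enumerate}
Indeed, by the upper bound in Lemma~\ref{lem:hyper}, two given vectors share a part in (b) with probability at most $(2\varepsilon)^{c'}$, where $c'=c'(\Gamma)>0$. This determines $\varepsilon$, and then the lower bound in the same lemma gives (a).

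Partition $\R^d$ into $M$ cells of equal $\gamma$-measure, and sample $JM$ independent tuples $(h_v)_v$. Consider the sets in (a) that are unions of cells, and the partitions in (b) into at most $1+1/\varepsilon$ unions of cells. There are at most $2^M+(1+1/\varepsilon)^M$ of them. For $J=J(\varepsilon,c)$ large, Hoeffding's inequality shows that with probability at least $3/4$ each of these events holds for at least $2cJM$ tuples.

Attach a unit vector to each cell, and let $z(h)$ be the vector of the cell containing $h$. Discard a tuple if its cells are met by at least $J'$ other tuples, if two of its entries share a cell, or if $|\ip{z(h_u)}{z(h_v)}-\tau_1|>\theta/(kJ')$ for some edge $uv$ of $F$. The first possibility has probability at most $k^2J/J'$. Choose $J'$ large, then $d$ large, and then the cells and their vectors so that $M$ is large and $z(h)$ is close to $h/\|h\|$ with high probability. In this way each tuple is discarded with probability at most $c/4$. So for some outcome at most $cJM$ tuples are discarded, and each of our events holds for a remaining tuple.

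Let $H$ be the graph on the cells formed by placing a copy of $F$ on every remaining tuple. Its degrees are at most $kJ'$. Let $G$ be the Gram matrix of the attached vectors. In the matrix $(1-\theta)G+\theta I$, replace the entries on the edges of $H$ by $\tau$. The absolute values of the changes in each row sum to at most $\theta$, so we obtain a correlation matrix. By~\eqref{eq:tau}, $\rho(H)\le\rho$.

Finally, take a partition of $V(H)$. If some part has measure at least $\varepsilon$, use (a). Otherwise, merge the parts into at most $1+1/\varepsilon$ groups of measure at most $2\varepsilon$ and use (b).
\end{proof}

\subsection{Proofs of the upper bounds in Theorems~\ref{thm:main}, \ref{thm:simplex}, and~\ref{thm:ball}}

\begin{proof}[Proof of Theorem~\ref{thm:main}~(2)]
Take $\rho_0<\rho$ close to $\rho$, and apply Lemma~\ref{lem:coloring} with $\varepsilon/2$ to get $t$ and a coloring. Let $F$ be the disjoint union of $K_{t,t}$ and a Kneser graph, chosen so that $\rho_0<\rho(F)<\rho$. Let $H$ be given by Lemma~\ref{lem:graph}.

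Suppose that there is a monochromatic unit-copy of $H$, and partition it according to the pieces. No piece contains a unit-copy of $F$. So there is a unit-copy of $K_{t,t}$, with sides $X$ and $X'$, whose points lie in distinct pieces of the same color.

Let $B(z,r)$ be the smallest ball containing $X$. Then $z$ is a convex combination $\sum_xp_xx$ of points of $X$ at distance $r$ from $z$. Hence every $x'\in X'$ satisfies $1=\sum_xp_x\|x'-x\|^2=\|x'-z\|^2+r^2$. It follows that $X$ or $X'$ lies in $B(z,1/\sqrt2)$. This ball then meets $t$ pieces of the same color, a contradiction.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:simplex}]
Apply Lemma~\ref{lem:coloring} with $\varepsilon/2$ and with $\rho_0<1/\sqrt2$ close to $1/\sqrt2$. Choose $j$ with $\rho(K_j)>\rho_0$. A monochromatic unit simplex lies in a ball of radius $1/\sqrt2$. So it meets fewer than $t$ pieces, and each of them contains fewer than $j$ of its vertices. Thus every $k\ge tj$ works.
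\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:ball}]
By a theorem of Rogers~\cite{Ro}, for every $\rho_0<\rho(H)$, the ball $B(0,R)$ can be covered by $(R/\rho_0+o(1))^n$ balls of radius $\rho_0$. None of them contains a unit-copy of $H$, so we can use one color for each.
\end{proof}

\section{Concluding remarks and open problems}\label{sec:open}

We found the best lower bound on the growth rate of $\chi_H(\R^n)$ in terms of $\rho(H)$. We did not determine this rate for any single graph.

\subsection{Individual graphs}
For the triangle, Theorem~\ref{thm:simplex} and the upper bound on $\chi(\R^n)$ leave the range from $2.224\dots$ to $2.598\dots$.

\begin{question}
Does $\chi(\R^n,\triangle_3)^{1/n}$ converge, and to what value?
\end{question}

\subsection{Larger balls}
By Theorem~\ref{thm:ball}, in balls of moderate radius the induced and non-induced problems have the same growth rate, and $K_m$ has the smallest rate among $m$-partite graphs. This supports the positive answers to Questions~7 and~8 of~\cite{ALS}.

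\begin{question}
For which graphs $H$ does Theorem~\ref{thm:ball} remain true beyond $R=\sqrt{\rho(H)^2+1/2}$?
\end{question}

\subsection{Growing simplices}
Since we argue by compactness, our proof gives no explicit estimate for the $o(1)$ terms. Theorem~\ref{thm:simplex} implies that $\chi(\R^n,\triangle_k)=(2+o(1))^n$ if $k=k(n)$ tends to infinity sufficiently slowly.

\begin{question}
Does this equality hold whenever $k\to\infty$ and $k=o(n)$?
\end{question}

\end{document}
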